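\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{label={\bf(\roman*)},itemsep=.5ex,leftmargin=1.3cm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
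\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lring}{\mathfrak{L}_{\mathrm{ring}}}
\newcommand{\Lloc}{\mathfrak{L}_{\mathrm{loc}}}
\newcommand{\Loag}{\mathfrak{L}_{\mathrm{oag}}}
\newcommand{\Lvf}{\mathfrak{L}_{\mathrm{vf}}}
\newcommand{\LWitt}{\mathfrak{L}_{\mathrm{Witt}}}

\title{The model theory of henselian fields of arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ax--Kochen/Ershov principles for all henselian valued fields of mixed characteristic $(0,p)$. An extension of such fields is elementary, or existentially closed, if and only if the same holds for the value groups and for the rings $\cO/p$. For elementary equivalence there is a dichotomy, governed by the torsion in a module of differentials. If this torsion is killed by $p^s$, the theory of the field is determined by the pointed value group and the ring $\cO/p^{s+2}$. If it is unbounded, the theory is determined by the pointed value group and the ring $\cO/p$ with predicates for the Witt polynomials. Such results were known for finitely ramified fields and for fields with $\cO/p$ semiperfect.
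\end{abstract}
\maketitle

\section{Introduction}

Our subject is the first-order theory of an arbitrary henselian valued field $(K,v)$ of mixed characteristic $(0,p)$. We ask how much of the valuation ring $\cO_K$ one must know, besides the value group $\Gamma_K$, in order to know this theory. The question goes back to the work of Ax and Kochen (\cite{AK65}) and Ershov (see \cite{Ers01}) on the $p$-adic numbers. Anscombe and Jahnke (\cite{AJ22}) answered it for unramified fields, where $\cO_K/p$ is the residue field. They showed that this field and $\Gamma_K$ control elementary equivalence and elementary extensions, and that both are stably embedded. With no hypothesis on ramification, the classical results (\cite{Bas91}, \cite{vdD14}) need the whole tower of rings $\cO_K/p^n$.

A single ring is known to suffice for two families of fields. The first consists of the finitely ramified fields. Elementary extensions of these were treated by Ershov and Ziegler (\cite{Ers01}, \cite{Zie72}), and elementary equivalence and existential closedness by Anscombe, Dittmann and Jahnke (\cite{ADJ24}). Lee and Lee (\cite{LL26}) recently found the smallest quotient of $\cO_K$ that works for a given ramification index. The second family consists of the fields with $\cO_K/p$ semiperfect, which include the perfectoid fields. Here Jahnke and Kartas (\cite{JK25}) treated extensions, and Jahnke, Ketelsen and Vermeulen (\cite{JKV26}) treated elementary equivalence, in an expansion $\LWitt$ of the language of rings by predicates for the Witt polynomials. Many fields belong to neither family: the maximal tamely ramified extension of $\QQ_p$ is one, and so is every infinitely ramified field with imperfect residue field.

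We remove these hypotheses altogether. The following invariant takes the place of the ramification index.

\begin{definition}[Cf.~Definitions \ref{def:s} and \ref{def:core}]
Let $R_K$ be the rank one valuation ring obtained by localising $\cO_K/\bigcap_np^n\cO_K$ at the radical of $(p)$. The {\bf torsion exponent} $s(K)\in\mathbb{N}\cup\{\infty\}$ is the least $s$ such that $p^s$ kills the torsion of $\Omega_{R_K/\ZZ}$.
\end{definition}

For a finite extension of $\QQ_p$ this is the valuation of the different, rounded up. It is $0$ for unramified fields, finite for finitely ramified fields, and infinite for perfectoid fields.

Part \ref{part:1} is algebraic. In Section \ref{sec:real} we describe the torsion of the differentials of a rank one valuation ring, starting from a theorem of Gabber and Ramero. In Section \ref{sec:lift} we lift homomorphisms from truncated valuation rings when that torsion is bounded. Section \ref{sec:smooth} contains the central step: an extension which, modulo a non-zero non-unit, maps back to an ultrapower of the base has almost no torsion in its relative differentials (Theorem \ref{thm:smooth}). Section \ref{sec:const} deals with unbounded torsion, and leads to the fact that it always comes from a perfectoid subfield once we saturate (Proposition \ref{prp:perfectoid}).

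Part \ref{part:2} draws the model-theoretic consequences. For elementary equivalence we obtain:

\begin{theorem}[Cf.~Theorem \ref{thm:complete}]\label{thm:A}
Let $(K,v)$ and $(L,v)$ be henselian valued fields of mixed characteristic $(0,p)$, and let $s=s(K)$. For $E\in\{K,L\}$ let $\cR(E)$ be
\begin{enumerate}
\item the ring $\cO_E/p$, if $s=0$;
\item the ring $\cO_E/\{x\mid v(x)\geq\rho\, v(p)\}$, for a fixed rational $\rho>s+\frac1{p-1}$, if $0<s<\infty$;
\item the $\LWitt$-structure $\cO_E/p$, if $s=\infty$.
\end{enumerate}
Then
$$
\cR(K)\equiv\cR(L)\ \textrm{ and }\ \underbrace{(\Gamma_K,v(p))\equiv(\Gamma_L,v(p))}_{\textrm{in }\Loag\textrm{ with a constant}}\ \Longleftrightarrow\ \underbrace{(K,v)\equiv(L,v)}_{\textrm{in }\Lvf}.
$$
\end{theorem}

Case (i) contains the principle of \cite{AJ22}, and case (iii) extends that of \cite{JKV26}. Case (ii) extends to infinitely ramified fields the bound of \cite{LL26} for wild ramification; that paper shows that the bound is sharp for every $s\geq2$ (Remark \ref{rem:sharp}). In case (iii) there are fields for which no ring $\cO/p^n$ suffices (Example \ref{ex:s}).

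For extensions, no case distinction and no extra structure are needed.

\begin{theorem}[Cf.~Theorem \ref{thm:MC}]\label{thm:B}
Let $(K,v)\subseteq(L,v)$ be henselian valued fields of mixed characteristic $(0,p)$. Then
$$
\underbrace{\cO_K/p\preceq\cO_L/p}_{\textrm{in }\Lring}\ \textrm{ and }\ \underbrace{\Gamma_K\preceq\Gamma_L}_{\textrm{in }\Loag}\ \Longleftrightarrow\ \underbrace{(K,v)\preceq(L,v)}_{\textrm{in }\Lvf}.
$$
The same holds for existential closedness, and for every bound on the number of quantifier alternations. Moreover, $p$ may be replaced by any $\varpi\in\cO_K$ with $\sqrt{\varpi\cO_K}=\sqrt{p\cO_K}$.
\end{theorem}

In a finitely ramified field one may take $\varpi$ to be a uniformizer, which gives back the principles relative to the residue field. The condition on $\varpi$ cannot be dropped (Example \ref{ex:small}). We prove nothing about fields of positive characteristic, where the analogous statement fails without further hypotheses; for what is known there, see \cite{JK25} and \cite{JS26}.

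Stable embeddedness survives up to an arbitrarily small loss of precision.

\begin{theorem}[Cf.~Theorem \ref{thm:SE}]
Let $(K,v)$ be henselian of mixed characteristic $(0,p)$, and let $0<\rho<1$ be rational. Every subset of $(\cO_K/p)^m$ which is definable in $(K,v)$, and is invariant under translation by elements of value at least $\rho\,v(p)$, is definable with parameters in the pure ring $\cO_K/p$.
\end{theorem}

The paper ends with a field in which this fails for $\rho=1$ (Example \ref{ex:SE}).

\part{The structure of real valuation rings}\label{part:1}

\section{Real valuation rings and their differentials}\label{sec:real}

We fix a prime $p$. We write $R/a$ for $R/aR$, and $M[a]$ for the kernel of multiplication by $a$ on a module $M$.

\begin{definition}
A {\bf real valuation ring} is a valuation ring $R$ of rank one and mixed characteristic $(0,p)$. Its valuation is denoted by $\nu$, and is normalised by $\nu(p)=1$. We call $R$ {\bf discrete} or {\bf dense} according to its value group, and we put $R_{\geq g}=\{x\in R\mid\nu(x)\geq g\}$.
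\end{definition}

A ring homomorphism $R\to S$ of real valuation rings is injective, since its kernel is a prime ideal not containing $p$. It preserves $\nu$, since it preserves the relations $p^a\mid x^b$ and $x^b\mid p^a$. Thus it is a faithfully flat extension. Every real valuation ring has a spherically complete extension (\cite{Kap42}).

We write $\LL$ for the cotangent complex, and $\Omega_R$ for $\Omega_{R/\ZZ}=\Omega_{R/\ZZ_{(p)}}$.

\begin{fact}[{\cite[Theorem 6.5.8(ii)]{GR03}}]
Let $R\subseteq S$ be an extension of valuation rings, where $R$ has perfect fraction field. Then $H_i(\LL_{S/R})=0$ for all $i>0$.
\end{fact}

Let $R\subseteq S$ be real valuation rings, and write $S=P/J$ with $P$ a polynomial ring over $R$. The Fact, with transitivity and flat base change, gives exact sequences
\begin{gather}
0\longrightarrow J/J^2\stackrel{d}{\longrightarrow}\Omega_{P/R}\otimes_PS\longrightarrow\Omega_{S/R}\longrightarrow0,\label{eq:conormal}\\
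0\longrightarrow\Omega_R\otimes_RS\longrightarrow\Omega_S\longrightarrow\Omega_{S/R}\longrightarrow0,\label{eq:trans}
\end{gather}
and, for non-zero $\varpi\in R$, an isomorphism
\begin{equation}\label{eq:H1}
\Omega_{S/R}[\varpi]\cong H_1(\LL_{(S/\varpi)/(R/\varpi)}).
\end{equation}
In particular, $\Omega_{S/R}$ is torsion-free if $R$ and $S$ are discrete, with a common uniformizer and a separable residue field extension.

Let $T_R$ be the torsion submodule of $\Omega_R$. For the algebraic closure of a local field, the next lemma goes back to Fontaine (\cite{Fon82}).

\begin{lemma}\label{lem:uniserial}
Let $R$ be a real valuation ring, and let $\tau,\tau'\in T_R$.
\begin{enumerate}
\item The annihilator of $\tau$ is principal. We write $|\tau|$ for the value of a generator.
\item We have $\tau'\in R\tau$ if and only if $|\tau'|\leq|\tau|$.
\item For every extension $R\subseteq S$, the map $T_R\to T_S$ is injective and preserves $|\cdot|$.
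\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that the fraction field $Q$ of $R$ is algebraically closed. Then $R/p\cong R^\flat/t$ for a perfect valuation ring $R^\flat$ and a non-zero $t\in R^\flat$ (\cite[Lemma 3.4]{Sch12}). As $\LL_{R^\flat/\FF_p}=0$, the complex $\LL_{(R/p)/\FF_p}$ is a copy of $R/p$ in homological degree $1$. Hence $\Omega_R=p\Omega_R$, and $\Omega_R[p]\cong R/p$ by \eqref{eq:H1}. Choose a generator $\tau_1$ of $\Omega_R[p]$ and elements $\tau_n$ with $p\tau_{n+1}=\tau_n$. Then $p^{-n}\mapsto\tau_n$ defines an isomorphism $Q/R\to T_R$, and (i) and (ii) follow.

In general, let $\bar R$ be an extension of $R$ with algebraically closed fraction field. By \eqref{eq:trans}, $T_R\otimes\bar R$ embeds into $T_{\bar R}$. Annihilators commute with the faithfully flat base change to $\bar R$, and inclusions of submodules can be tested there. This gives (i) and (ii). The same argument, applied to $S$, gives (iii).
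\end{proof}

\begin{definition}\label{def:s}
The {\bf torsion exponent} $s(R)$ is the least $s\in\mathbb N$ with $p^sT_R=0$, and is $\infty$ if there is none.
\end{definition}

By the lemma, $s(R)\leq s(S)$ whenever $R\subseteq S$, and $T_R=pT_R$ if $s(R)=\infty$.

\begin{lemma}\label{lem:discrete}
If $R$ is discrete with value group $\frac1e\ZZ$, then $s(R)\leq1+\nu(e)$. If $e=1$, then $s(R)=0$.
\end{lemma}
\begin{proof}
The case $e=1$ follows from \eqref{eq:H1}. In general we may assume that $R$ is complete. Then $R=C[\pi]$, where $C$ is a Cohen ring and $\pi$ is a root of an Eisenstein polynomial $f$ of degree $e$ over $C$ (\cite{Coh46}). Since $T_C=0$, the module $T_R$ embeds into $\Omega_{R/C}=R/f'(\pi)$. The non-zero terms of $f'(\pi)$ have distinct values modulo $\ZZ$, so $\nu(f'(\pi))\leq\nu(e\pi^{e-1})<1+\nu(e)$.
\end{proof}

Spherical completeness will be used to extend linear maps.

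\begin{lemma}\label{lem:HB}
Let $R$ and $S$ be real valuation rings, with $S$ spherically complete.
\begin{enumerate}
\item Let $0\leq a<b\leq\infty$, and let $R$ act on $M=S_{\geq a}/S_{\geq b}$ through a homomorphism $R\to S/S_{\geq b-a}$. Then $\operatorname{Ext}^1_R(E,M)=0$ for every torsion-free $R$-module $E$.
\item Each ring $S/p^s$ is injective as a module over itself.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Cosets of $S$-submodules of $M$ are balls, so $M$ is linearly compact over $S$, and hence algebraically compact (\cite{War69}). This means that finitely solvable systems of linear equations are solvable, so it remains true over $R$. Thus $M$ is a pure-injective $R$-module, while $E$ is flat.

(ii) Let $h$ be a linear map from an ideal $\mathfrak b/p^s$ to $S/p^s$. If $b\in\mathfrak b$ divides $p^s$, then $h(b)$ is killed by $p^s/b$, and so is divisible by $b$. The balls $\{x\mid bx\equiv h(b)\}$ are therefore non-empty, and they are nested. A common point extends $h$, and Baer's criterion applies.
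\end{proof}

\section{Two lifting theorems}\label{sec:lift}

Two maps from $R$ to $S$, or to quotients of $S$, {\bf agree to order $h$} if they induce the same map $R\to S/S_{\geq h}$. Our first lifting theorem is Newton's method, in the style of \cite{Elk73}, with infinitely many variables.

\begin{theorem}[Newton Lifting]\label{thm:newton}
Let $R$ and $S$ be extensions of a real valuation ring $R_0$, with $S$ spherically complete. Suppose that $\delta\in R_0\setminus\{0\}$ kills the torsion of $\Omega_{R/R_0}$, and let $g>2\nu(\delta)$. Then every $R_0$-algebra homomorphism $\varphi:R\to S/S_{\geq g}$ agrees to order $g-\nu(\delta)$ with an $R_0$-algebra homomorphism $R\to S$.
\end{theorem}
\begin{proof}
Put $h=g-\nu(\delta)$. Write $R=P/J$ with $P=R_0[X_i\mid i\in I]$. By \eqref{eq:conormal}, $N=J/J^2$ is a submodule of the free $R$-module $\Lambda$ on the $dX_i$. Let $N'\subseteq\Lambda$ be the preimage of the torsion of $\Lambda/N$, so that $\delta N'\subseteq N$ and $\Lambda/N'$ is torsion-free.

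Lift $\varphi$ to an $R_0$-algebra homomorphism $\chi:P\to S$; then $\chi(J)\subseteq S_{\geq g}$. Consider $M=S_{\geq h}/S_{\geq2h}$ and $M_1=S_{\geq g}/S_{\geq g+h}$, on which $R$ acts through $\varphi$. Multiplication by $\delta$ is an isomorphism $M\to M_1$, and $\chi$ induces an $R$-linear map $o:N\to M_1$. Define $\lambda:N'\to M$ by $\delta\lambda(x)=o(\delta x)$. For $f\in J$, the element $\lambda(df)$ is then the class of $\chi(f)$. By Lemma \ref{lem:HB}, $\lambda$ extends to $\Lambda$.

Let $l_i\in S_{\geq h}$ represent $\lambda(dX_i)$, and define $\chi':P\to S$ by $\chi'(X_i)=\chi(X_i)-l_i$. For $f\in J$, Taylor's formula gives
$$
\chi'(f)\equiv\chi(f)-\sum_i\chi(\partial f/\partial X_i)\,l_i\equiv0\pmod{S_{\geq2h}}.
$$
So $\chi'$ agrees with $\chi$ to order $h$, and we have replaced $g$ by $2h$, which doubles $g-2\nu(\delta)$. Iterating, we obtain a sequence of homomorphisms $P\to S$ which converges pointwise. Its limit kills $J$.
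\end{proof}

\begin{corollary}\label{cor:nonzero}
If $R$ is dense, then $T_R\neq0$.
\end{corollary}
\begin{proof}
Suppose that $T_R=0$, and let $S\supseteq R$ be spherically complete. By Theorem \ref{thm:newton} with $R_0=\ZZ_{(p)}$ and $\delta=1$, the Frobenius map $R\to S/p$ lifts to a homomorphism $\Phi:R\to S$. If $0<\nu(x)<1$, then $\Phi(x)\equiv x^p\pmod p$ gives $\nu(\Phi(x))>\nu(x)$. But $\Phi$ preserves $\nu$.
\end{proof}

Over $\ZZ_{(p)}$, Newton's method requires $g>2s(R)$. We can remove the factor $2$, because the torsion is detected by a single derivation, whose exponential we can form. Divided powers play a similar role in Fontaine's \cite{Fon85}. For discrete rings, compare \cite{LL26}.

\begin{theorem}[Exponential Lifting]\label{thm:exp}
Let $R$ and $S$ be spherically complete real valuation rings, let $s(R)\leq s<\infty$ with $s$ an integer, and let $g>s+\frac1{p-1}$. Then every ring homomorphism $\varphi:R\to S/S_{\geq g}$ agrees to order $g-s$ with a ring homomorphism $R\to S$.
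\end{theorem}
\begin{proof}
We first find a linear map $D:\Omega_R\to R/p^s$ which is injective on $T_R$. We may assume that there is a non-zero $\tau\in T_R$. By Lemma \ref{lem:uniserial}(i), $R\tau$ embeds into $R/p^s$. It also embeds into $\Omega_R/p^s\Omega_R$, because $T_R\cap p^s\Omega_R=p^sT_R=0$. By Lemma \ref{lem:HB}(ii) there is a map $D$ which is injective on $R\tau$. By Lemma \ref{lem:uniserial}(ii), it is injective on $T_R$.

Write $R=P/J$ with $P=\ZZ_{(p)}[X_i\mid i\in I]$, denote the quotient map by a bar, and let $N=J/J^2\subseteq\Lambda$ be as in the previous proof. Lift the derivation $R\to R/p^s$ given by $D$ to a derivation $\partial:P\to P$. Then $\partial J\subseteq J+p^sP$, and so
\begin{equation}\label{eq:stable}
\partial^jJ\subseteq J+p^sP\quad\textrm{for all }j.
\end{equation}
Define a linear map $c:N\to R$ by $p^sc(f)=\overline{\partial f}$.

We claim that the embedding $N\to\Lambda\oplus R$, $f\mapsto(df,c(f))$, has torsion-free cokernel. Suppose that $(df,c(f))=a(\omega,r)$ with $a\neq0$. The class of $\omega$ in $\Omega_R$ is torsion. The linear form $dX_i\mapsto\overline{\partial X_i}$ on $\Lambda$ lifts $D$ and sends $df$ to $p^sar$, so it sends $\omega$ to $p^sr$. Thus $D$ kills the class of $\omega$, which is therefore zero. Hence $\omega=df'$ for some $f'\in N$, and then $f=af'$ and $r=c(f')$. This proves the claim.

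Put $h=g-s$ and $\kappa=h-\frac1{p-1}>0$. Lift $\varphi$ to $\chi:P\to S$. It induces a linear map $o$ from $N$ to $M=S_{\geq g}/S_{\geq g+\kappa}$. By the claim and Lemma \ref{lem:HB}(i), there are a linear map $\lambda:\Lambda\to M$ and an element $m\in M$ with
$$
o(f)=\lambda(df)+c(f)m\quad\textrm{for all }f\in N.
$$
Represent $m$ by $p^s\epsilon$, where $\nu(\epsilon)\geq h$. Since $\nu(j!)\leq\frac{j-1}{p-1}$, we have $\nu(\epsilon^j/j!)\geq h+(j-1)\kappa$ for $j\geq1$. Hence the series
$$
\chi_1=\sum_{j\geq0}\frac{(-\epsilon)^j}{j!}\,\chi\circ\partial^j
$$
converges. By Leibniz's rule it is a ring homomorphism $P\to S$, and it agrees with $\chi$ to order $h$. Let $f\in J$. By \eqref{eq:stable}, the terms of $\chi_1(f)$ with $j\geq2$ have value at least $s+h+\kappa=g+\kappa$. The term with $j=1$ represents $-c(f)m$. So $\chi_1(f)$ lies in $S_{\geq g}$ and represents $\lambda(df)$.

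Now let $l_i\in S_{\geq g}$ represent $\lambda(dX_i)$, and put $\chi_2(X_i)=\chi_1(X_i)-l_i$. As $h\geq\kappa$, the maps $\chi$ and $\chi_1$ give the same action of $P$ on $M$. Taylor's formula therefore yields $\chi_2(J)\subseteq S_{\geq g+\kappa}$. We have replaced $g$ by $g+\kappa$ without changing $\chi$ to order $g-s$. Iterating and passing to the limit finishes the proof.
\end{proof}

\section{The Almost Smoothness Theorem}\label{sec:smooth}

Let $R$ be a real valuation ring, let $\varpi\in R$ be a non-zero non-unit, and put $A=R/\varpi$. Given an ultrafilter $U$, we write $A^*$ for the localisation of the ultrapower $A^U$ at its nilradical. Thus we invert the sequences $(x_i)$ with $\lim_U\nu(x_i)=0$. For an $A$-module $N$ we put $N^*=N^U\otimes_{A^U}A^*$; this is an exact functor of $N$. The link between this construction and almost mathematics is explained in \cite{JK25}.

\begin{theorem}[Almost Smoothness]\label{thm:smooth}
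Let $R\subseteq S$ be real valuation rings, and suppose that there is an $R$-algebra homomorphism $S\to(R/\varpi)^*$, for some $\varpi$ and $U$ as above. If $R$ is discrete, suppose also that $S$ has the same value group. Then the torsion of $\Omega_{S/R}$ is killed by elements of $R$ of arbitrarily small value.
\end{theorem}
\begin{proof}
We are free to replace $\varpi$ by any non-unit dividing it. If $R$ is discrete, with residue field $k$, take $\varpi$ to be a uniformizer. Then the residue field $S/\varpi$ embeds into $k^U$ over $k$, and so is separable over $k$. By \eqref{eq:H1}, $\Omega_{S/R}$ is torsion-free, and the element $1$ does the job.

Let $R$ be dense. Call a module {\em almost zero} if it is killed by the maximal ideal $\fm$ of $R$. As $\fm=\fm^2$, such modules are closed under extensions. By Corollary \ref{cor:nonzero} there is a non-zero $\tau\in T_R$. We may assume that $\varpi$ is a $p$-th power, that it divides $p$, and that $\nu(\varpi)\leq|\tau|$. Put $A=R/\varpi$ and $B=S/\varpi$. Since $d\varpi\in p\Omega_R$, we have $\Omega_A=\Omega_R/\varpi\Omega_R$ and $\Omega_B=\Omega_S/\varpi\Omega_S$. The snake lemma applied to \eqref{eq:trans} gives an exact sequence
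$$
\Omega_R[\varpi]\otimes_RS\stackrel{\alpha}{\longrightarrow}\Omega_S[\varpi]\longrightarrow\Omega_{S/R}[\varpi]\longrightarrow\Omega_A\otimes_AB\stackrel{\beta}{\longrightarrow}\Omega_B.
$$
Some multiple $\tau'\in R\tau$ has $|\tau'|=\nu(\varpi)$. By Lemma \ref{lem:uniserial} it generates $\Omega_S[\varpi]$, so $\alpha$ is surjective.

It remains to show that $\ker\beta$ is almost zero. Indeed, $\Omega_{S/R}[\varpi]$ is then almost zero, and by induction so is each $\Omega_{S/R}[\varpi^n]$.

The given map $B\to A^*$ yields a natural map $\eta_N:N\otimes_AB\to N^*$ for every $A$-module $N$. We claim that $\ker\eta_N$ is almost zero. Both functors of $N$ are exact, and every element of $N\otimes B$ comes from a finitely generated submodule of $N$. Such a submodule has a finite filtration with cyclic quotients. So we may assume that $N=R/\mathfrak b$ with $\varpi\in\mathfrak b$. Put $b=\inf\nu(\mathfrak b)$, and let $x\in S$ have $\nu(x)<b$. By density there is $r\in R$ with $\nu(x)\leq\nu(r)<b$. If $\lim_U\nu(x_i)=0$, then $x_ir\notin\mathfrak b$ for almost all $i$. Hence $r$ is non-zero in $N^*$. As $x$ divides $r$, we get $\eta_N(x)\neq0$. Thus $\ker\eta_N$ consists of classes of elements of value at least $b$, and $\fm$ kills these. This proves the claim.

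The ultrapower of the derivation $d:A\to\Omega_A$ localises to a derivation $A^*\to(\Omega_A)^*$. Composing with $B\to A^*$, we obtain a linear map $\Omega_B\to(\Omega_A)^*$, whose composition with $\beta$ is $\eta_{\Omega_A}$. So $\ker\beta\subseteq\ker\eta_{\Omega_A}$, as required.
\end{proof}

\section{Constants and unbounded torsion}\label{sec:const}

The basic source of unbounded torsion is a semiperfect subring. The following lemma is well known; see \cite{Bou23} for a stronger statement.

\begin{lemma}\label{lem:semiperfect}
Let $R_0\subseteq R$ be real valuation rings, where $R_0$ is dense and the Frobenius map of $R_0/p$ is surjective. Then $s(R_0)=\infty$, and $\Omega_{R/R_0}$ is torsion-free.
\end{lemma}
\begin{proof}
Every element of $R_0$ has the form $y^p+pz$, so $\Omega_{R_0}$ is $p$-divisible. Hence so is $T_{R_0}$, which is non-zero by Corollary \ref{cor:nonzero}. Therefore $s(R_0)=\infty$, and $T_{R_0}$ generates $T_R$ by Lemma \ref{lem:uniserial}. Thus $\Omega_{R_0}\otimes R$ is a divisible submodule of $\Omega_R$ which contains all the torsion, and the quotient is torsion-free.
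\end{proof}

To obtain a converse we study the ring of {\bf constants} $R^\nabla$, that is, the common kernel of all derivations $R\to R$. A {\bf higher derivation} of length $n$ is a ring homomorphism $H=\sum_{i<n}H_iZ^i:R\to R[Z]/Z^n$ with $H_0=\mathrm{id}$.

\begin{lemma}\label{lem:HS}
Let $R$ be spherically complete, with residue field $k$, and suppose that $s(R)=\infty$. Let $n\geq2$.
\begin{enumerate}
\item Every higher derivation of length $n$ fixes $R^\nabla$ pointwise.
\item If $b\in R$ has residue outside $k^p$, there is a higher derivation $H$ of length $n$ with $H_1(b)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q=R[1/p]$. A higher derivation $H$ of length $n$ extends to a unipotent automorphism of $Q[Z]/Z^n$ fixing $Z$. Its logarithm is $\sum_{0<i<n}D_iZ^i$, where the $D_i$ are derivations of $Q$. They are polynomials in the $H_j$ with rational coefficients, so they map $R$ into $p^{-N}R$ for some $N$. Hence they kill $R^\nabla$, and (i) follows.

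For (ii), put $E=\Omega_R/T_R$. Since $T_R=pT_R$, every derivation from $R$ to a module killed by a power of $p$ factors through $E$. This applies to $R\to\Omega_k$, so $db\notin\fm E$, where $\fm$ is the maximal ideal. It follows that $R\,db$ is free of rank one and that $E/R\,db$ is torsion-free. By Lemma \ref{lem:HB}(i) there is a derivation $H_1:R\to R$ with $H_1(b)=1$. This settles the case $n=2$.

It remains to extend a higher derivation $H$ of length $n$ to one of length $n+1$. With the $D_i$ as above, let $H_n'$ be the coefficient of $Z^n$ in $\exp(\sum_{0<i<n}D_iZ^i)$. Then $H+H'_nZ^n$ is a ring homomorphism $R\to Q[Z]/Z^{n+1}$, and $H_n'(R)\subseteq p^{-N'}R$ for some $N'$. The other coefficients preserve $R$, so $H'_n$ induces a derivation $R\to p^{-N'}R/R$. This factors through $E$. As $\operatorname{Ext}^1_R(E,R)=0$, it lifts to a derivation $D':R\to p^{-N'}R$. We take $H_n=H_n'-D'$.
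\end{proof}

\begin{theorem}\label{thm:const}
Let $R$ be spherically complete with value group $\RR$, and suppose that $s(R)=\infty$. Then every $x\in R^\nabla$ is a $p^m$-th power modulo $p$, for every $m\geq1$.
\end{theorem}
\begin{proof}
Put $q=p^m$, and suppose that $x$ is not a $q$-th power modulo $p$. For $a\leq1$, the set $\{y\mid\nu(x-y^q)\geq a\}$ is empty or a ball, because $y\mapsto y^q$ is additive modulo $p$. By spherical completeness, some $y\in R$ maximises $\nu(x-y^q)$. Write $x-y^q=z^qu$, where $u$ is a unit and $\nu(z^q)<1$. The residue of $u$ is not a $q$-th power: if $u\equiv b^q\pmod\fm$, then $y+zb$ would improve on $y$. Hence $u\equiv b^{p^j}\pmod\fm$ for some $j<m$ and some $b$ whose residue is not a $p$-th power.

Let $H$ be a higher derivation of length $q$ with $H_1(b)=1$. For every $r\in R$ we have $H(r^q)\equiv r^q\pmod p$. As $H(x)=x$, this gives
$$
z^qH(u)\equiv H(x-y^q)\equiv z^qu\pmod p,
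$$
so $H(u)\equiv u\pmod\fm$. On the other hand, every element of $\fm$ is divisible by the $q$-th power of an element of $\fm$, so $H$ maps $\fm$ into $\fm[Z]$. Therefore $H(u)\equiv H(b)^{p^j}\pmod\fm$, and here the coefficient of $Z^{p^j}$ is $1$ modulo $\fm$. This is a contradiction.
\end{proof}

\part{The Model Theory}\label{part:2}

\section{Cores, levels and languages}

From now on, valued fields are of mixed characteristic $(0,p)$ unless we say otherwise, and their valuations are all denoted by $v$. We use the language $\Lring$ of rings, its expansion $\Lvf$ by a predicate for the valuation ring, its expansion $\Lloc$ by a predicate for the maximal ideal of a local ring, and the language $\Loag$ of ordered abelian groups.

Let $\Delta_K$ be the smallest convex subgroup of $\Gamma_K$ containing $v(p)$, and let $\Delta_K^-$ be the largest one not containing it. The corresponding coarsenings of $v$ are $v_0$, with value group $\Gamma_K/\Delta_K$, and $v_1$, with value group $v_1K=\Gamma_K/\Delta^-_K$. There is a unique order-preserving homomorphism $\nu:\Delta_K\to\RR$ with $\nu(v(p))=1$. For $x\in\cO_K$ we write $\nu(x)$ for $\nu(v(x))$, which is taken to be $\infty$ if $v(x)\notin\Delta_K$.

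\begin{definition}\label{def:core}
The {\bf real core} of $K$ is the real valuation ring $R_K=\cO_{v_1}/\fm_{v_0}$, and we put $s(K)=s(R_K)$. A {\bf level} of $K$ is an element $\gamma\in\QQ\otimes\Delta_K$ with $\nu(\gamma)>0$. For a level $\gamma$ we put
$$
I_\gamma=\{x\in\cO_K\mid v(x)\geq\gamma\},\qquad\cO_{K,\gamma}=\cO_K/I_\gamma,
$$
and regard $\cO_{K,\gamma}$ as an $\Lloc$-structure.
\end{definition}

The fraction field of $R_K$ is $Kv_0$. The nilpotent elements of $\cO_{K,\gamma}$ are those with $\nu>0$, and inverting all other elements gives $R_K/I_\gamma R_K$. Hence a ring embedding $\varphi:\cO_{L,\gamma}\to\cO_{F,\gamma}$, where $\gamma$ is a level of a common subfield, induces a homomorphism
$$
\varphi_R:R_L\longrightarrow R_F/(R_F)_{\geq\nu(\gamma)}.
$$

\begin{lemma}\label{lem:core}
Let $K$ be a valued field, and let $F=K^U$ be an ultrapower.
\begin{enumerate}
\item If $K$ is $\aleph_1$-saturated, then $R_K$ is spherically complete, and is either discrete or has value group $\RR$.
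\item If $\varpi\in\cO_K$ and $v(\varpi)$ is a level, then $R_F/\varpi=(R_K/\varpi)^*$. If $R_K$ is discrete, then $R_F$ has the same value group.
\item We have $s(F)=s(K)$. Thus $s(K)$ depends only on the theory of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is standard (see \cite{AK16}). A nest of balls in $R_K$ has a countable cofinal subnest, and each condition $\nu(x-a)\geq r$ or $\nu(x)=r$ is a countable conjunction of definable conditions.

For (ii), an element $(x_i)$ of $\cO_F$ has $\nu$-value $\lim_U\nu(x_i)$, which gives the second statement. Also, $(R_K/\varpi)^U$ is obtained from $\cO_F/\varpi$ by inverting some of the elements with $\nu=0$. Inverting the remaining ones gives both $(R_K/\varpi)^*$ and $R_F/\varpi$.

For (iii), we know that $s(K)\leq s(F)$. Suppose that $s=s(K)$ is finite, and let $\tau\in T_{R_F}$. By (ii), Theorem \ref{thm:smooth} applies to $R_K\subseteq R_F$. So there are $\delta$ of arbitrarily small value such that $\delta\tau$ lies in $\Omega_{R_K}\otimes R_F$, and hence in its torsion submodule $T_{R_K}\otimes R_F$. Then $|\tau|\leq s+\nu(\delta)$ for all such $\delta$, so $|\tau|\leq s$. Finally, elementarily equivalent fields embed into ultrapowers of each other.
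\end{proof}

An embedding is {\bf $n$-elementary}, written $\preceq_n$ for inclusions, if it preserves the truth values of all prenex formulas with at most $n$ alternating blocks of quantifiers. So $\preceq_0$ means substructure, $\preceq_1$ means existentially closed, and $\preceq_\infty$ is $\preceq$. The method of diagrams gives the following for $1\leq n<\infty$.
\begin{itemize}
\item[(D1)] $A\preceq_nB$ if and only if $B$ has an $(n-1)$-elementary embedding over $A$ into some (equivalently, every) $|B|^+$-saturated elementary extension of $A$.
\item[(D2)] Every $\exists_n$-sentence true in $A$ is true in $B$ if and only if $A$ has an $(n-1)$-elementary embedding into some (equivalently, every) $|A|^+$-saturated elementary extension of $B$.
\end{itemize}
By induction on $n$, (D1) shows that an $n$-elementary embedding of valued fields induces $n$-elementary embeddings of value groups, of the structures $\cO_{K,\gamma}$, and of the $\LWitt$-structures of Section \ref{sec:complete}.

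\begin{remark}\label{rem:lang}
The ring $\cO_{K,\gamma/N}$ is the quotient of $\cO_{K,\gamma}$ by the ideal defined by $x^N=0$. So an $n$-elementary embedding at level $\gamma$ induces one at level $\gamma/N$. If $\gamma=v(\varpi)$, then $\cO_{K,\gamma}=\cO_K/\varpi$, and its non-units are exactly its zero-divisors. The maximal ideal is then both existentially and universally definable, so $\Lring$ and $\Lloc$ give the same $n$-elementary embeddings.
\end{remark}

\section{Embedding lemma}

We now pass from real cores to valued fields. Step 2 below is the usual embedding argument in residue characteristic zero (\cite{Bas91}, \cite{Kuh94}), and the reduction to it by coarsening is also standard (see \cite{AJ22}, \cite{ADJ24}). The point is to control the embedding on $v_1L$ and on a residue ring at the same time.

\begin{proposition}[Embedding Lemma]\label{prp:emb}
Let $L$ and $F$ be henselian extensions of a valued field $K$. Suppose that $F$ is $|L|^+$-saturated and that $\Gamma_L/(\Gamma_K+\Delta_L)$ is torsion-free. Let $\gamma$ be a level of $K$, let $0<h\leq\nu(\gamma)$, and suppose we are given
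\begin{enumerate}
\item an $\Lloc$-embedding $\varphi:\cO_{L,\gamma}\to\cO_{F,\gamma}$,
\item an $R_K$-algebra homomorphism $\Phi:R_L\to R_F$ which agrees with $\varphi_R$ to order $h$, and
\item an embedding of ordered groups $\psi:v_1L\to v_1F$ over $v_1K$.
\end{enumerate}
Then there is an embedding of valued fields $\iota:L\to F$ over $K$ which induces $\psi$, and which satisfies $\iota(x)\equiv\varphi(x)\pmod{I_{\gamma'}}$ for all $x\in\cO_L$ and all levels $\gamma'$ of $K$ with $\nu(\gamma')<h$.
\end{proposition}
\begin{proof}
For a valued field $E$ put $G_E=E^\times/(1+\fm_{v_0})$, and write $[x]$ for the class of $x$. This group contains $(Ev_0)^\times$, and $v_1$ is defined on it. The conditions $[x]=[y]$, $v_1(x)=v_1(y)$ and $v_0(x)>v_0(y)$ are countable conjunctions of $\Lvf$-formulas, so the saturation of $F$ applies to them.

\smallskip
{\bf Step 1: Extending $\Phi$ to $G_L$.}
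The map $\Phi$ extends to a field embedding $Lv_0\to Fv_0$. In $G_L$ we have $G_K\cap(Lv_0)^\times=(Kv_0)^\times$. So the identity of $G_K$ and $\Phi$ combine to a homomorphism $\sigma_0:G'\to G_F$, where $G'=G_K\cdot(Lv_0)^\times$. Both $\Phi$ and $\psi$ preserve $\nu$, and therefore $v_1\circ\sigma_0=\psi\circ v_1$.

The quotient $G_L/G'$ is $\Gamma_L/(\Gamma_K+\Delta_L)$, so its finitely generated subgroups are free. Hence $\sigma_0$ extends, compatibly with $\psi$, to every subgroup of $G_L$ that is finitely generated over $G'$. By saturation it extends to a homomorphism $\sigma:G_L\to G_F$ with $v_1\circ\sigma=\psi\circ v_1$. Since $\psi$ fixes $v_1(p)$, the map $\sigma$ induces an embedding of ordered groups $v_0L\to v_0F$.

\smallskip
{\bf Step 2: Realising $\sigma$.}
In this step we use the valuation $v_0$, which has residue characteristic zero and is henselian on $L$ and $F$. Choose a maximal pair consisting of a field $K\subseteq E\subseteq L$ and an embedding $\iota:E\to F$ over $K$ with $[\iota x]=\sigma[x]$ for all $x\in E^\times$. An immediate extension of $E$ does not change $G_E$, so $E$ is henselian.

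Suppose that $x\in L$ is a unit whose residue is not in $Ev_0$. Choose $x'\in F$ with $[x']=\sigma[x]$. If the residue of $x$ is algebraic over $Ev_0$, let $f$ be a monic lift of its minimal polynomial; by Hensel's Lemma we may assume that $f(x)=0$ and $(\iota f)(x')=0$. Now $x\mapsto x'$ extends $\iota$ to $E(x)$. The extension is compatible with $\sigma$, since every non-zero polynomial in $x$ (of degree less than $\deg f$, in the algebraic case) is an $E$-multiple of one with integral coefficients and non-zero residue. Hence $Ev_0=Lv_0$.

Suppose next that $v_0(x)\notin v_0E$. We may assume that the order of $v_0(x)$ modulo $v_0E$ is infinite or is a prime $\ell$. Choose $x'$ with $[x']=\sigma[x]$. In the second case, Hensel's Lemma and $Ev_0=Lv_0$ let us assume that $x^\ell\in E$ and $x'^\ell=\iota(x^\ell)$. Again $x\mapsto x'$ extends $\iota$ compatibly with $\sigma$, since every non-zero polynomial in $x$ (of degree less than $\ell$, in the second case) has a unique term of least value. Hence $L/E$ is immediate.

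Finally, $E$ has no proper immediate algebraic extension. So any $x\in L\setminus E$ is a pseudo-limit of a pseudo-Cauchy sequence in $E$ of transcendental type. By saturation the image sequence has a pseudo-limit $x'\in F$, and $x\mapsto x'$ extends $\iota$ by \cite[Theorem 2]{Kap42}. We conclude that $E=L$.

\smallskip
By construction, $\iota$ induces $\psi$ and $\Phi$. So for $x\in\cO_L$, the element $\iota(x)$ differs from a representative of $\varphi(x)$ by an element of $\cO_F$ with $\nu\geq h$. This gives the stated congruences. As $\varphi$ is an $\Lloc$-embedding, it also shows that $\iota$ maps $\cO_L$ into $\cO_F$ and $\fm_L$ into $\fm_F$. Thus $\iota$ is an embedding for $v$.
\end{proof}

\section{Relative model completeness}

If the target is an ultrapower of the base field, then the Almost Smoothness Theorem supplies the homomorphism $\Phi$.

\begin{proposition}\label{prp:back}
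Let $K\subseteq L$ be henselian, and let $F$ be an $|L|^+$-saturated ultrapower of $K$. Let $\gamma,\gamma'$ be levels of $K$ with $\nu(\gamma')<\nu(\gamma)$. Let $\varphi:\cO_{L,\gamma}\to\cO_{F,\gamma}$ be an $\Lloc$-embedding over $\cO_{K,\gamma}$, and let $\psi:v_1L\to v_1F$ be an embedding over $v_1K$. Then there is an embedding $\iota:L\to F$ over $K$ which induces $\psi$ and is congruent to $\varphi$ modulo $I_{\gamma'}$.
\end{proposition}
\begin{proof}
We first check that $\Gamma_L/(\Gamma_K+\Delta_L)$ is torsion-free. Suppose that $m\beta\in\alpha+\Delta_L$, with $m\geq1$, $\beta\in\Gamma_L$ and $\alpha\in\Gamma_K$. Applying $\psi$, we see that $|mx-\alpha|\leq Nv(p)$ is solvable in $\Gamma_F$ for some $N$. So it has a solution $\beta'\in\Gamma_K$, and then $\beta-\beta'\in\Delta_L$.

Put $g=\nu(\gamma)$. If $R_K$ is discrete, then $R_F$ has the same value group, and because of $\psi$ so does $R_L$. In that case let $\varpi\in\cO_K$ lift a uniformizer of $R_K$; otherwise choose $\varpi\in\cO_K$ with $0<\nu(\varpi)\leq g$. Then $\varphi_R$ induces an $R_K$-algebra homomorphism $R_L\to R_F/\varpi=(R_K/\varpi)^*$. By Theorem \ref{thm:smooth}, the torsion of $\Omega_{R_L/R_K}$ is killed by some $\delta\in R_K$ with $2\nu(\delta)<g$ and $\nu(\gamma')<g-\nu(\delta)$. By Lemma \ref{lem:core}(i) and Theorem \ref{thm:newton}, $\varphi_R$ agrees to order $g-\nu(\delta)$ with an $R_K$-algebra homomorphism $R_L\to R_F$. Now apply Proposition \ref{prp:emb}.
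\end{proof}

The embedding $\iota$ is controlled on $v_1L$, but not on all of $\Gamma_L$, and only at a lower level than $\varphi$. The next definition allows for both losses.

\begin{definition}
An extension $K\subseteq L$ of henselian fields is {\bf $n$-good} if
\begin{enumerate}
\item $\cO_{K,\gamma}\preceq_n\cO_{L,\gamma}$ for some level $\gamma$ of $K$, and
\item the inclusion $v_1K\to v_1L$ is induced by some $n$-elementary embedding $\psi_0:\Gamma_K\to\Gamma_L$ which fixes $v(p)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
If $K\subseteq L$ is $n$-good, where $0\leq n\leq\infty$, then $K\preceq_nL$.
\end{lemma}
\begin{proof}
It suffices to treat finite $n$, and we use induction, the case $n=0$ being trivial. Let $n\geq1$, and let $F$ be an $|L|^+$-saturated ultrapower of $K$. By (D1) there are $(n-1)$-elementary embeddings $\varphi:\cO_{L,\gamma}\to\cO_{F,\gamma}$ over $\cO_{K,\gamma}$, and $\psi_1:\Gamma_L\to\Gamma_F$ such that $\psi_1\circ\psi_0$ is the inclusion. Then $\psi_1$ fixes $v(p)$, and it induces an embedding $\psi:v_1L\to v_1F$ over $v_1K$.

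Proposition \ref{prp:back} gives $\iota:L\to F$ over $K$, inducing $\psi$ and congruent to $\varphi$ modulo $I_{\gamma/2}$. The extension $\iota(L)\subseteq F$ is $(n-1)$-good: condition (i) holds at level $\gamma/2$ by Remark \ref{rem:lang}, and (ii) is witnessed by $\psi_1$. By induction $\iota$ is $(n-1)$-elementary, and (D1) gives $K\preceq_nL$.
\end{proof}

\begin{theorem}[Relative model completeness]\label{thm:MC}
Let $K\subseteq L$ be henselian, let $\gamma$ be a level of $K$, and let $1\leq n\leq\infty$. Then
$$
\underbrace{\cO_{K,\gamma}\preceq_n\cO_{L,\gamma}}_{\textrm{in }\Lloc}\ \textrm{ and }\ \underbrace{\Gamma_K\preceq_n\Gamma_L}_{\textrm{in }\Loag}\ \Longleftrightarrow\ \underbrace{K\preceq_nL}_{\textrm{in }\Lvf}.
$$
If $\gamma=v(\varpi)$, then $\Lloc$ may be replaced by $\Lring$.
\end{theorem}
\begin{proof}
The left-hand side implies that the extension is $n$-good, so Lemma \ref{lem:good} applies. The converse was noted after (D2), and the last sentence follows from Remark \ref{rem:lang}.
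\end{proof}

This contains Theorem \ref{thm:B}, since $\sqrt{\varpi\cO_K}=\sqrt{p\cO_K}$ says exactly that $v(\varpi)$ is a level. The theorem fails for smaller values of $v(\varpi)$.

\begin{example}\label{ex:small}
Let $x\in\FF_p[[t]]$ be transcendental over $\FF_p(t)$. Let $k$ be the $t$-adic henselization of $\FF_p(t,x^p)$, and put $l=k(x)$. Then $l/k$ is an immediate extension of degree $p$, and $\cO_k/t=\cO_l/t=\FF_p$. So the analogue of Theorem \ref{thm:MC} in characteristic $p$ is false.

Now let $K$ be the fraction field of a strict Cohen ring with residue field $k$, and let $L=K(a^{1/p})$, where $a$ lifts $x^p$. Then $L$ is unramified, with residue field $l$. Compose the $p$-adic valuations with the $t$-adic ones, and let $\varpi\in K$ lift $t$. The resulting henselian fields have the same value group and the same ring $\cO/\varpi$. But $K$ is not existentially closed in its proper algebraic extension $L$.
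\end{example}

\section{Completeness}\label{sec:complete}

We begin with the structure of fields of infinite torsion exponent.

\begin{proposition}\label{prp:perfectoid}
Let $K$ be $\aleph_1$-saturated with $s(K)=\infty$, and put $R=R_K$. Let $\cP$ be the set of elements of $R$ which are $p^m$-th powers for all $m$. Then $R^\nabla$ is a complete, dense real valuation ring, and each of its elements is a convergent sum of elements of $\cP$. The Frobenius map of $R^\nabla/p$ is surjective, so the fraction field of $R^\nabla$ is perfectoid.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:discrete} and \ref{lem:core}(i), $R$ is spherically complete with value group $\RR$. Derivations $R\to R$ are $p$-adically continuous and kill $\cP$. They extend to $Kv_0$, where their common kernel is a relatively algebraically closed subfield with valuation ring $R^\nabla$. So $R^\nabla$ is complete, and it contains all roots in $R$ of elements of $\cP$.

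By saturation there is $t\in\cP$ with $\frac14\leq\nu(t)\leq\frac12$. Its roots show that $R^\nabla$ is dense. Let $x\in R^\nabla$, and lift it to $\tilde x\in K$. By Theorem \ref{thm:const}, the conditions
$$
2v(\tilde x-y)\geq v(p),\qquad\exists z\ y=z^{p^m}\quad(m\geq1)
$$
on $y$ are finitely satisfiable in $K$, and hence satisfiable. Thus $x=y_0+tx'$ with $y_0\in\cP$ and $x'\in R^\nabla$. Iterating, we get $x=\sum_jt^jy_j$ with all $t^jy_j\in\cP$. In particular, $x$ is congruent modulo $p$ to a finite sum of $p$-th powers of elements of $R^\nabla$.
\end{proof}

Together with Lemma \ref{lem:semiperfect}, this shows that $s(K)=\infty$ if and only if, for an $\aleph_1$-saturated elementary extension $F$ of $K$, the real core $R_F$ contains the valuation ring of a perfectoid field.

For any ring $A$, the Witt polynomial $w_m=\sum_{i\leq m}p^iX_i^{p^{m-i}}$ induces a ring homomorphism
$$
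w_m:W_{m+1}(A/p)\longrightarrow A/p^{m+1}.
$$
We let $\LWitt$ be $\Lring$ with an $(m+1)$-ary predicate for each $m$, interpreted in $\cO_K/p$ as the kernel of $w_m$. Up to quantifier-free interdefinability, this is the language introduced in \cite{JKV26}. That paper uses it to lift embeddings when $\cO_K/p$ is semiperfect. We apply the same idea to the subring $R^\nabla$.

\begin{lemma}\label{lem:Witt}
Let $K$ and $L$ be $\aleph_1$-saturated, with $s(K)=\infty$, and let $\varphi:\cO_K/p\to\cO_L/p$ be an $\LWitt$-embedding. Then $\varphi_R:R_K\to R_L/p$ lifts to a homomorphism $R_K\to R_L$.
\end{lemma}
\begin{proof}
We first check that $\varphi_R$ preserves the kernel of $w_m$. Let $a_0,\dots,a_m\in\cO_{v_1}$ satisfy $w_m(a)\in p^{m+1}\cO_{v_1}$. Choose $c\in\cO_K$ with $\nu(c)=0$ such that all $c^{p^i}a_i$ lie in $\cO_K$ and
$$
w_m\big((c^{p^i}a_i)_i\big)=c^{p^m}w_m(a)\in p^{m+1}\cO_K.
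$$
Since $\varphi$ preserves the predicates and $\varphi_R(c)$ is a unit, we get $w_m(\varphi_R(a))=0$ in $R_L/p^{m+1}$.

Hence $w_m(a)\mapsto w_m(\varphi_R(a))$ is a well-defined ring homomorphism $\varphi_m$ from the image of $w_m$ in $R_K/p^{m+1}$ to $R_L/p^{m+1}$. It sends $z^{p^m}$ to the $p^m$-th power of any lift of $\varphi_R(z)$. So the $\varphi_m$ are defined on $\cP$, and are compatible there. By Proposition \ref{prp:perfectoid}, they are defined and compatible on $R_0=R_K^\nabla$. Their limit is a homomorphism $R_0\to R_L$ which agrees with $\varphi_R$ modulo $p$. We use it to view $R_L$ as an extension of $R_0$. By Lemma \ref{lem:semiperfect}, $\Omega_{R_K/R_0}$ is torsion-free, and Theorem \ref{thm:newton} applies with $\delta=1$ and $g=1$.
\end{proof}

\begin{theorem}[Relative completeness]\label{thm:complete}
Let $K$ and $L$ be henselian, and define $\cR(K)$ and $\cR(L)$ as in Theorem \ref{thm:A}, using $\Lloc$ in case (ii). For $1\leq n<\infty$, the following are equivalent:
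\begin{enumerate}
\item every $\exists_n$-sentence true in $K$ is true in $L$;
\item the same holds for $\cR(K)$ and $\cR(L)$, and for $(\Gamma_K,v(p))$ and $(\Gamma_L,v(p))$.
\end{enumerate}
In particular, Theorem \ref{thm:A} holds.
\end{theorem}
\begin{proof}
That (i) implies (ii) follows from (D2). Assume (ii). By Lemma \ref{lem:core}(iii) we may replace $K$ by an $\aleph_1$-saturated ultrapower, and we may assume that $L$ is $|K|^+$-saturated. By (D2) there are $(n-1)$-elementary embeddings $\varphi:\cR(K)\to\cR(L)$ and $\psi_0:(\Gamma_K,v(p))\to(\Gamma_L,v(p))$. The underlying ring of $\cR(K)$ is $\cO_{K,\gamma}$ with $\gamma=\rho\,v(p)$, where we put $\rho=1$ if $s\in\{0,\infty\}$. By Remark \ref{rem:lang}, $\varphi$ is $(n-1)$-elementary in $\Lloc$ in all three cases.

There is a homomorphism $\Phi:R_K\to R_L$ which agrees with $\varphi_R$ to some order $h>0$. This follows from Theorem \ref{thm:newton} over $\ZZ_{(p)}$ if $s=0$, from Theorem \ref{thm:exp} if $0<s<\infty$, and from Lemma \ref{lem:Witt} if $s=\infty$. We apply Proposition \ref{prp:emb} over the base field $\QQ$, noting that $\Gamma_K/\Delta_K$ is torsion-free. It gives an embedding $\iota:K\to L$ which induces the same map on $v_1K$ as $\psi_0$, and is congruent to $\varphi$ modulo $I_{\gamma/N}$ for large $N$. So $\iota(K)\subseteq L$ is $(n-1)$-good. By Lemma \ref{lem:good} the embedding $\iota$ is $(n-1)$-elementary, and (D2) gives (i).

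Theorem \ref{thm:A} follows by letting $n$ vary, since the maximal ideal of a local ring is $\Lring$-definable.
\end{proof}

\begin{corollary}
Let $K$ be henselian with $s=s(K)<\infty$. The theory of $K$ is axiomatised by henselianity and mixed characteristic $(0,p)$, together with the theories of $(\Gamma_K,v(p))$ and of the ring $\cO_K/p^{s+2}$. If $p$ is odd, the ring $\cO_K/p^{s+1}$ suffices. In particular, $K$ is decidable if and only if its pointed value group and this ring are.
\end{corollary}

\begin{remark}\label{rem:sharp}
Suppose that $K$ is finitely ramified, with $v(p)$ equal to $e$ times the least positive value. By Lemma \ref{lem:discrete}, Theorem \ref{thm:A} applies to $\cO_K/\fm_K^N$ as soon as $N>e\big(1+\nu(e)+\frac1{p-1}\big)$. Lee and Lee \cite[Main Theorems A and C]{LL26} proved this, and showed that no smaller $N$ works for all such fields if $p$ divides $e$. Taking $e=(p-1)p^{s-1}$, we see that for $s\geq2$ one cannot allow $\rho=s+\frac1{p-1}$ for all fields of torsion exponent at most $s$.
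\end{remark}

That no fixed ring $\cO/p^n$ works for all fields follows from examples of Kartas (\cite{Kar24}; see also \cite{JKV26}). The next example shows that the two sides of our dichotomy cannot be separated by any one such ring.

\begin{example}\label{ex:s}
Let $E$ be the henselization of $\QQ(t)$ for the Gauss extension of the $p$-adic valuation. For $n\geq2$, adjoin compatible systems of $p$-power roots to form
$$
K=E\big(p^{1/p^\infty}\big),\qquad L_n=E\big((p+p^nt)^{1/p^\infty}\big).
$$
These fields are infinitely ramified and have imperfect residue field. The ring $\cO_{L_n}$ is the union of the rings $\cO_E[X]/(X^{p^j}-p-p^nt)$. Their differentials are generated by $dt$ and $dX$, subject to $p^jX^{p^j-1}dX=p^n\,dt$. For $j\geq n$ the torsion is cyclic with annihilator $(p^n)$, so $s(L_n)=n$. For $K$ the relation is $p^jX^{p^j-1}dX=0$, so $s(K)=\infty$. Hence $K\not\equiv L_n$, although $\cO_K/p^n\cong\cO_{L_n}/p^n$ and both pointed value groups are $(\ZZ[1/p],1)$.
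\end{example}

\section{Stable embeddedness}

As in \cite{AJ22}, the embedding lemma also describes the induced structure.

\begin{theorem}\label{thm:SE}
Let $K$ be henselian, and let $\gamma,\gamma'$ be levels with $\nu(\gamma')<\nu(\gamma)$. Let $X\subseteq\cO_{K,\gamma'}^m$ be definable in the valued field $K$, with parameters. Then its preimage $Y\subseteq\cO_{K,\gamma}^m$ is definable, with parameters, in the pure ring $\cO_{K,\gamma}$.
\end{theorem}
\begin{proof}
We may assume that $\gamma'\geq\gamma/2$. Let $L\succeq K$, and let $a,b\in\cO_{L,\gamma}^m$ have the same $\Lring$-type over $\cO_{K,\gamma}$. By compactness it suffices to show that $a$ satisfies the formula defining $Y$ if and only if $b$ does.

Embed $L$ elementarily over $K$ into an $|L|^+$-saturated ultrapower $F$ of $K$. There is an elementary embedding $\varphi:\cO_{L,\gamma}\to\cO_{F,\gamma}$ over $\cO_{K,\gamma}$ with $\varphi(a)=b$. Apply Proposition \ref{prp:back} to $\varphi$ and the inclusion $v_1L\to v_1F$. We obtain $\iota:L\to F$ over $K$ with $\iota(a)\equiv b\pmod{I_{\gamma'}}$. The extension $\iota(L)\subseteq F$ is $\infty$-good, at level $\gamma/2$, so $\iota$ is elementary. Therefore $a$ lies in $Y$ if and only if $\iota(a)$ does, and this holds if and only if $b$ does.
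\end{proof}

If $K$ is finitely ramified and $\gamma$ is the least positive value, then $\cO_{K,\gamma}$ and $\cO_{K,\gamma/2}$ are both the residue field. So we recover its stable embeddedness from \cite{AJ22} and \cite{ADJ24}. When $\cO_K/p$ is semiperfect, \cite{JKV26} shows that the structure induced on it is ring-definable with parameters, with no loss. In general, however, one cannot take $\gamma'=\gamma$.

\begin{example}\label{ex:SE}
Let $\ell\neq p$ be a prime, and let $K=\QQ_p(p^{1/\ell^\infty})$. Writing $t^q$ for the class of $p^q$, we have
$$
\cO_K/p=\FF_p\big[t^q\ \big|\ q\in\ZZ[1/\ell],\ q\geq0\big]/(t).
$$
Let $Y\subseteq(\cO_K/p)^2$ be the image of $\{(x,y)\in\cO_K^2\mid xy^p=p\}$. We show that $Y$ is not definable in the ring $\cO_K/p$, even with parameters.

For $\epsilon\in\ZZ[1/\ell]$ with $0<\epsilon\leq\frac1{2p}$, the rule $t^q\mapsto t^q(1+q\,t^{1-\epsilon})$ defines a ring automorphism $\sigma$ of $\cO_K/p$. It fixes $t^q$ for $q\geq\epsilon$, so it fixes any given finite set of parameters once $\epsilon$ is small enough. Choose $a=\ell^{-j}<\epsilon$ with $\ell^j\equiv1\pmod p$, and put $b=(1-a)/p\in\ZZ[1/\ell]$. Then $(t^a,t^b)\in Y$, and $\sigma$ sends this pair to $(t^a(1+t^{1-\epsilon}),t^b)$. Any lift $(x,y)$ of the latter has
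$$
x=p^a(1+p^{1-\epsilon}+\xi),\quad\nu(\xi)\geq1-a,\qquad y=p^b(1+\eta),\quad\nu(\eta)\geq1-b.
$$
Since $p(1-b)>1$, we have $(1+\eta)^p\equiv1\pmod p$. Hence $\nu(xy^p/p-1)=1-\epsilon$, and in particular $xy^p\neq p$. So $\sigma$ does not preserve $Y$.
\end{example}

\begin{thebibliography}{JKV26}

\bibitem[ADJ24]{ADJ24} S.~Anscombe, P.~Dittmann and F.~Jahnke, \emph{Ax--Kochen--Ershov principles for finitely ramified henselian fields}, Trans. Amer. Math. Soc. 377 (2024); arXiv:2305.12145.

\bibitem[AJ22]{AJ22} S.~Anscombe and F.~Jahnke, \emph{The model theory of Cohen rings}, Confluentes Math. 14 (2022), no.~2; arXiv:1904.08297.

\bibitem[AK16]{AK16} S.~Anscombe and F.-V.~Kuhlmann, \emph{Notes on extremal and tame valued fields}, J. Symb. Log. 81 (2016).

\bibitem[AK65]{AK65} J.~Ax and S.~Kochen, \emph{Diophantine problems over local fields II}, Amer. J. Math. 87 (1965).

\bibitem[Bas91]{Bas91} \c{S}.~A.~Basarab, \emph{Relative elimination of quantifiers for Henselian valued fields}, Ann. Pure Appl. Logic 53 (1991).

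\bibitem[Bou23]{Bou23} T.~V.~Bouis, \emph{Cartier smoothness in prismatic cohomology}, arXiv:2211.16371.

\bibitem[Coh46]{Coh46} I.~S.~Cohen, \emph{On the structure and ideal theory of complete local rings}, Trans. Amer. Math. Soc. 59 (1946).

\bibitem[vdD14]{vdD14} L.~van den Dries, \emph{Lectures on the model theory of valued fields}, in: Model theory in algebra, analysis and arithmetic, Lecture Notes in Math. 2111, Springer, 2014.

\bibitem[Elk73]{Elk73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[Ers01]{Ers01} Yu.~L.~Ershov, \emph{Multi-valued fields}, Kluwer, 2001.

\bibitem[Fon82]{Fon82} J.-M.~Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982).

\bibitem[Fon85]{Fon85} J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\ZZ$}, Invent. Math. 81 (1985).

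\bibitem[GR03]{GR03} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[JK25]{JK25} F.~Jahnke and K.~Kartas, \emph{Beyond the Fontaine--Wintenberger theorem}, J. Amer. Math. Soc. 38 (2025); arXiv:2304.05881.

\bibitem[JKV26]{JKV26} F.~Jahnke, M.~Ketelsen and F.~Vermeulen, \emph{AKE principles in roughly deeply ramified henselian valued fields}, arXiv:2609.15376.

\bibitem[JS26]{JS26} F.~Jahnke and J.~van der Schaaf, \emph{AKE principles for deeply ramified fields}, arXiv:2603.29528.

\bibitem[Kap42]{Kap42} I.~Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. 9 (1942).

\bibitem[Kar24]{Kar24} K.~Kartas, \emph{Decidability via the tilting correspondence}, Algebra Number Theory 18 (2024).

\bibitem[Kuh94]{Kuh94} F.-V.~Kuhlmann, \emph{Quantifier elimination for henselian fields relative to additive and multiplicative congruences}, Israel J. Math. 85 (1994).

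\bibitem[LL26]{LL26} J.~Lee and W.~Lee, \emph{On the structure of certain valued fields II}, arXiv:2610.08395.

\bibitem[Sch12]{Sch12} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[War69]{War69} R.~B.~Warfield, Jr., \emph{Purity and algebraic compactness for modules}, Pacific J. Math. 28 (1969).

\bibitem[Zie72]{Zie72} M.~Ziegler, \emph{Die elementare Theorie der henselschen K\"orper}, Dissertation, Universit\"at zu K\"oln, 1972.

\end{thebibliography}

\end{document}
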